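\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\title{A Deterministic $O(\log m/\log\log m)$-Competitive Algorithm for\\
Online Minimum Cost Matching with Delays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online Minimum cost Bipartite Perfect Matching with Delays (MBPMD)
problem, an algorithm pairs $m$ requests with $m$ servers that appear over
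time in a metric space. It pays the distance of every pair and the waiting
time of every item. Kuo recently gave a deterministic
$O(\log m)$-competitive algorithm. The same ratio was the best known for the
non-bipartite version, for which Ashlagi et al.\ proved a lower bound of
$\Omega(\log m/\log\log m)$.

We give deterministic $O(\log m/\log\log m)$-competitive algorithms for both
versions. They work in every metric space and are told neither the space nor
$m$. Hence the optimal ratio of the non-bipartite version is
$\Theta(\log m/\log\log m)$, with or without randomization.

For the MBPMD problem on the line, on trees, and in normed spaces of fixed
dimension, we also give a randomized $O(\sqrt{\log m})$-competitive
algorithm. This is within a factor $O(\sqrt{\log\log m})$ of the known lower
bound. The optimal bipartite ratio in general metric spaces remains open.
\end{abstract}

\section{Introduction}

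A dispatcher who assigns drivers to passengers seldom knows whether a better
driver is about to become available. Deciding at once risks a long trip, and
hesitating keeps both sides waiting. The Minimum cost Bipartite Perfect
Matching with Delays (MBPMD) problem~\cite{ACK,Ashlagi} models this choice:
$m$ requests and $m$ servers appear over time in a metric space, and the cost
of a solution is its total distance plus its total waiting time. In the
Minimum cost Perfect Matching with Delays (MPMD) problem of Emek, Kutten, and
Wattenhofer~\cite{EKW}, there are $2m$ items of a single type, and every pair
is allowed. An algorithm is $c$-competitive if its expected cost never exceeds
$c$ times the offline optimum $\OPT$. The adversary is oblivious.

On an $n$-point metric space given in advance, tree embeddings yield
randomized $O(\log n)$-competitive algorithms for both problems~\cite{ACK}.
The strongest lower bounds are due to Ashlagi et al.~\cite{Ashlagi}. Every
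randomized algorithm has ratio $\Omega(\log m/\log\log m)$ for the MPMD
problem and $\Omega(\sqrt{\log m/\log\log m})$ for the MBPMD problem, even on
the line.

For unknown metric spaces, the first guarantees were polynomial in
$m$~\cite{BKS,BKLS,AJF}. Dufay and Wattenhofer reached $O(\log^5m)$ for the
MPMD problem and asked to close the gap to the lower bound~\cite{DW}.
Ahmadian, Chawla, Kumar, Purohit, and Zhang lowered the ratio to
$O(\log m)$~\cite{ACKPZ}. Independently, Kuo obtained $O(\log m)$ for both
problems~\cite{Kuo26}, by a new analysis and an extension of the Virtual
Robust Matching algorithm~\cite{Kuo24}. These algorithms are deterministic. To
our knowledge, no ratio $o(\log m)$ was known for either problem, even for
randomized algorithms on the line.

\subsection{Our Contribution and Techniques}

Our main result improves the main theorem of~\cite{Kuo26} in the same model.

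\begin{theorem}\label{thm:main}
The MBPMD problem has a deterministic $O(\log m/\log\log m)$-competitive
algorithm in every metric space. The algorithm needs no prior information
about the metric space or $m$.
\end{theorem}

Theorem~\ref{thm:nb} gives the same bound for the MPMD problem, where it is
optimal. Theorem~\ref{thm:line} gives a randomized
$O(\sqrt{\log m})$-competitive algorithm for the MBPMD problem on the line, on
trees, and in normed spaces of fixed dimension. For randomized algorithms on
the line, the bipartite problem is therefore strictly easier than the
non-bipartite one.

\paragraph{Layers.}
The analyses in~\cite{ACKPZ,Kuo26} pay $O(\OPT)$ for each of about $\log m$
scales of waiting time. We space the scales by a factor
$\rho=(\log m)^{\Theta(1)}$, which leaves $O(\log m/\log\log m)$ of them. For
each scale $\lambda$ we build a \emph{layer}, a tentative solution of cost
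$O(\OPT)$ whose decisions lag $\lambda$ behind the input. An item that a layer
fails to cover waits about $\rho\lambda$ for the next layer. If every layer
missed $\OPT/\lambda$ items, each would cost $\rho\OPT$ and nothing would be
gained. The main task is to miss $\rho$ times fewer items on average.

\paragraph{Tilted costs.}
A layer is assembled from optimal partial matchings of prefixes of the input.
Such a matching can disagree with the global optimum along an alternating path
that spans a long time and whose two states cost almost the same. We break
these near-ties by \emph{tilting} the costs: a waiting request is made more
expensive, and a waiting server cheaper by the same amount. The number of long
near-ties is then at most a second difference of the optimal value, viewed as
a concave function of the tilt. When the layers cycle through $\rho$ tilts,
these second differences telescope.

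\paragraph{Extension to the MPMD problem.}
A tilt needs two types of items. Without them, we use moat
growing~\cite{GW,BKLS}, slowed down as in~\cite{ACKPZ}, to obtain a forest of
total length $O(\OPT)$ that contains a path for every pair of some perfect
matching. The layers are built from these paths by Gaussian elimination over
$\mathbb F_2$. The number of missed items is a difference of two ranks, and
these differences telescope as well.

\paragraph{Extension to lines and trees.}
Here we tilt in space as well as in time, and we draw the tilt at random. A
long path is then a near-tie only with probability $O(\epsilon)$, where
$\epsilon$ is the rate at which the algorithm values waiting. The resulting
ratio is $O(1/\epsilon+\epsilon\log m)$. The analysis follows an alternating
path from each waiting item, as in~\cite{Kuo26}, and groups waiting items by
age, as in~\cite{ACKPZ}.

\subsection{Other Related Work}

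\paragraph{Special cases and variants.}
Constant ratios are known for the MPMD problem on two points~\cite{ESW}, and
the ratio is $O(h)$ on trees of height $h$~\cite{ACK}. Other work treats
concave delays~\cite{ARV,ACKPZ}, size-based and convex delays~\cite{GSU}, and
delay functions that differ between items~\cite{AGLSU}.

\paragraph{Online metric matching without delays.}
Net costs of augmenting paths drive the algorithm of Raghvendra~\cite{Rag16},
on which~\cite{Kuo24,Kuo26} build. It is $O(\log m)$-competitive on the
line~\cite{Rag18}, where $\Omega(\sqrt{\log m})$ is a lower bound~\cite{PS}.

\paragraph{Perturbation and rebuilding.}
Perturbing costs to make an optimum unique or stable is the idea behind the
isolation lemma~\cite{MVV} and follow-the-perturbed-leader~\cite{KV}.
Rebuilding a solution at geometrically growing scales goes back to Bentley and
Saxe~\cite{BS}.

\section{Preliminaries}

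\subsection{Problem Definition}

The input is a set $V$ of $2m$ \emph{items} in a metric space $(X,d)$. Item
$v$ appears at time $a_v\ge0$ at location $x_v$, and only then does the
algorithm learn its type and its distances to earlier items. We abbreviate
$d(x_u,x_v)$ to $d(u,v)$. In the MBPMD problem, half of the items are
requests, half are servers, and an \emph{edge} is a request--server pair. In
the MPMD problem, every pair of items is an edge. For an edge $e=uv$, let
$a(e)=\max\{a_u,a_v\}$. Matching $e$ at a time $t\ge a(e)$ is irrevocable and
costs $d(u,v)+(t-a_u)+(t-a_v)$. Every item must be matched. Logarithms are to
base $2$.

\subsection{The Time-Augmented Distance}

Let $D(u,v)=d(u,v)+|a_u-a_v|$, and let $D(F)=\sum_{e\in F}D(e)$ for an edge
set $F$.

\begin{lemma}[\cite{AJF}]\label{lem:opt}
In both problems, $\OPT$ is the minimum of $D(M)$ over perfect matchings $M$.
\end{lemma}

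\subsection{Plans}

It is convenient to let an algorithm retract a pair by paying its distance
again. For the MBPMD problem, let $\Gamma=\mathbb Z$, with $\sigma_v=1$ for
requests and $\sigma_v=-1$ for servers. For the MPMD problem, let
$\Gamma=\mathbb F_2$ and $\sigma_v=1$. Define the following vectors in
$\Gamma^V$:
\[
 \partial(uv)=\sigma_u\one_u+\sigma_v\one_v,\qquad
 \partial F=\sum_{e\in F}\partial e,\qquad
 g(t)=\sum_{v:\,a_v\le t}\sigma_v\one_v .
\]
We view $z\in\Gamma^V$ as a multiset of $|z|=\sum_v|z_v|$ units. If the
coordinates of $z$ sum to zero, $\|z\|$ denotes the least total distance $d$
of a pairing of its units, where positive units are paired with negative ones
if $\Gamma=\mathbb Z$. Both $|\cdot|$ and $\|\cdot\|$ satisfy the triangle
inequality.

The \emph{defect} of an edge set $F$ is $\df(F)=|\sigma-\partial F|$. In the
bipartite case it equals $\sum_v|1-\deg_F(v)|$. For a matching, it is the
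number of unmatched items.

\begin{definition}
A \emph{plan} maintains online a vector $y(t)\in\Gamma^V$ that is supported on
the arrived items and has coordinate sum zero. It starts from $0$ and is a
right-continuous step function with finitely many jumps. Its cost is the sum
of its \emph{waiting cost} $\int|g(t)-y(t)|\,dt$ and its \emph{moving cost}
$\sum_t\|y(t)-y(t^-)\|$.
\end{definition}

The next lemma combines lazy simulation with doubling. Both techniques are
standard, and Appendix~\ref{app:red} contains the proof.

\begin{lemma}\label{lem:red}
Let $R(N)$ be $\log N/\log\log N$ or $\sqrt{\log N}$. Suppose that for every
sufficiently large $N$ and every $B>0$, some plan has expected cost
$O(R(N)B)$ on all inputs in $(X,d)$ with at most $N$ items and $\OPT\le B$.
Then there is an $O(R(m))$-competitive algorithm on $(X,d)$ that knows neither
$m$ nor $\OPT$. It is deterministic if the plans are, and it uses no more
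information about $(X,d)$ than they do.
\end{lemma}

From now on, $N$ and $B$ are given, $|V|\le N$, and $\OPT\le B$.

\section{The Layered Algorithm}\label{sec:alg}

This section describes the plan for the MBPMD problem.
Section~\ref{sec:tilt} defines the offline problem that it solves repeatedly,
and Section~\ref{sec:layers} explains how layers are combined.
Sections~\ref{sec:desc} and~\ref{sec:basic} construct the layers and collect
the facts needed later.

\subsection{Tilted Costs}\label{sec:tilt}

A \emph{gauge} is a function $p:V\to\mathbb R$ with $|p(u)-p(v)|\le D(u,v)$
for all $u,v$. Fix gauges $p_0,\dots,p_k$, where $p_0(v)=a_v$. Only $p_0$ is
used before Section~\ref{sec:line}. A \emph{tilt} is a vector
$\eta\in\mathbb R^{k+1}$ with $|\eta|_1\le1/2$. For a request $r$ and a server
$s$, let
\[
 c_\eta(rs)=D(r,s)+\sum_j\eta_j\bigl(p_j(r)-p_j(s)\bigr)
 \in\bigl[\tfrac12D(r,s),\tfrac32D(r,s)\bigr].
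\]
For a \emph{penalty} $q>0$, define
\[
 \val_{\eta,q}(F)=c_\eta(F)+q\df(F),\qquad
 \Phi(\eta,q)=\min_F\val_{\eta,q}(F),
\]
where $F$ ranges over all edge sets. Deleting an edge at an item of degree at
least two does not increase the value, so some matching attains the minimum.
We call such a matching \emph{$(\eta,q)$-optimal}. Each of its edges satisfies
\begin{equation}\label{eq:short}
 D(e)\le2c_\eta(e)\le4q,
\end{equation}
since otherwise deleting $e$ would help. The same notions apply to any subset
of $V$, with the defect counted on that subset only.

\subsection{Layers}\label{sec:layers}

This subsection applies to both problems. A \emph{layer with lookahead
$\lambda$} is an edge set $F$ such that, for every edge $e$, the input up to
time $a(e)+\lambda$ determines whether $e\in F$. Let $F_0,\dots,F_K$ be layers
with lookaheads $\lambda_i=\rho^i\lambda_0$. Put
$I_i=[\lambda_i,\lambda_{i+1})$ for $i<K$ and $I_K=[\lambda_K,\infty)$. The
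\emph{layered plan} is
\begin{equation}\label{eq:plan}
 y(t)=\sum_{i=0}^K\ \sum_{e\in F_i:\ t-a(e)\in I_i}\partial e .
\end{equation}
It adopts an edge of $F_i$ once the edge is certain to be known, and retracts
it when the next layer takes over.

\subsection{Algorithm Description}\label{sec:desc}

Let $\rho=\lceil(\log N)^{1/4}\rceil\ge2$, $\delta=1/(2\rho)$, and
$K=\lceil\log_\rho(10N)\rceil$. For $0\le i\le K$, set
\[
 q_i=\rho^iB/N,\qquad \eta_i=(i\bmod\rho)\,\delta,\qquad
 \tau_i=64\rho q_i,\qquad \lambda_i=2\tau_i .
\]
Here $\eta_i$ is a scalar tilt for the gauge $p_0$. We describe $F=F_i$ and
drop the index $i$. The times $s_j=j\tau$, $j\in\mathbb Z$, are
\emph{checkpoints}. An edge $uv$ \emph{crosses} $s_j$ if $a_u\le s_j<a_v$. At
time $s_j+\tau/2$, the algorithm performs two steps.
\begin{enumerate}
\item Compute an $(\eta,q)$-optimal matching $M_j$ of all arrived items. Let
$S_j$ consist of the edges of $M_j$ that cross $s_j$.
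\item Let $V_j$ be the set of items arriving in $(s_{j-1},s_j]$. Choose an
edge set $E_j$ on $V_j$ that minimizes
\[
 D(E_j)+\rho\lambda\sum_{v\in V_j}\bigl|1-\deg_{S_{j-1}\cup E_j\cup S_j}(v)\bigr|.
\]
\end{enumerate}
Any fixed rule may resolve ties. The layer is $F=\bigcup_j(S_j\cup E_j)$, and
the algorithm follows the layered plan~\eqref{eq:plan}.

\subsection{Basic Properties}\label{sec:basic}

An edge of $S_j\cup E_j$ has $a(e)>s_{j-1}$ and is chosen at time
$s_j+\tau/2$, so $F$ has lookahead $\lambda$. By Eq.~\eqref{eq:short}, an edge
of $S_j$ crosses no checkpoint other than $s_j$. Step~2 therefore has the
following consequence.

\begin{lemma}\label{lem:best}
Among the edge sets whose edges crossing $s_j$ are exactly $S_j$ for every
$j$, the layer $F$ minimizes $D(F)+\rho\lambda\df(F)$.
\end{lemma}

By Lemma~\ref{lem:opt}, $0\le\Phi\le\frac32B$. As a minimum of affine
functions, $\Phi$ is nondecreasing in $q$ and concave in $\eta$. An optimal
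matching $M$ has $D(M)\le2\Phi\le3B$, so $\Phi$ is $3B$-Lipschitz in each
coordinate of $\eta$. Let $\mathbf e_j$ be the $j$th unit vector. For a step
size $\delta$ with $|\eta|_1+\delta\le1/2$, define
\begin{align*}
 \Delta(\eta,q)&=\Phi(\eta,q)-\Phi(\eta,q/2)\in[0,\tfrac32B],\\
 \Theta_j(\eta,q)&=2\Phi(\eta,q)-\Phi(\eta+\delta\mathbf e_j,q)
                  -\Phi(\eta-\delta\mathbf e_j,q)\in[0,3B].
\end{align*}
Every edge set $A$ has $\val_{\eta,q/2}(A)\ge\Phi(\eta,q/2)$, which rearranges
to
\begin{equation}\label{eq:defect}
 \df(A)\le\frac2q\bigl(\val_{\eta,q}(A)-\Phi(\eta,q)+\Delta(\eta,q)\bigr).
\end{equation}

Let $M$ be a matching and $P$ a path whose edges lie alternately inside and
outside $M$. We impose no condition on the ends of $P$. The \emph{net cost} of
$P$ is $\varphi_M(P)=c_\eta(P\setminus M)-c_\eta(P\cap M)$. If $P$ is a path
in $M\sd M'$ for another matching $M'$, then $\varphi_{M'}(P)=-\varphi_M(P)$.
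Flipping $P$, that is, passing to $M\sd P$, changes only the degrees of its
two ends. Hence
\begin{equation}\label{eq:flip}
 \val_{\eta,q}(M\sd P)\le\val_{\eta,q}(M)+\varphi_M(P)+2q .
\end{equation}
In particular, $\varphi_M(P)\ge-2q$ if $M$ is $(\eta,q)$-optimal.

\section{Analysis}\label{sec:analysis}

Section~\ref{sec:ledger} bounds the cost of the plan by the lengths and
defects of its layers. Sections~\ref{sec:tight} and~\ref{sec:one} bound these
by $\Delta$ and $\Theta_0$, and Section~\ref{sec:sum} adds up the bounds.

\subsection{Bounding the Total Cost by the Layers}\label{sec:ledger}

\begin{lemma}\label{lem:layers}
In both problems, if $\df(F_K)=0$, then the layered plan costs at most
\[
 N\lambda_0+\sum_{i=0}^K\bigl(2D(F_i)+\rho\lambda_i\df(F_i)\bigr).
\]
\end{lemma}
\begin{proof}
An edge $uv\in F_i$ is adopted once and retracted at most once, so it adds at
most $2d(u,v)$ to the moving cost.

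Define $\tilde y(t)_v=(\partial F_i)_v$ if $t-a_v\in I_i$, and
$\tilde y(t)_v=0$ if $t-a_v<\lambda_0$. The contributions of $uv\in F_i$ to
$y$ and to $\tilde y$ differ only at its earlier end, and only for a total
time of at most $2|a_u-a_v|$. Thus the moving cost plus $\int|y-\tilde y|$ is
at most $2\sum_iD(F_i)$. Finally, $g(t)_v-\tilde y(t)_v$ equals $\sigma_v$
while $t-a_v\in[0,\lambda_0)$, and equals $(\sigma-\partial F_i)_v$ while
$t-a_v\in I_i$. This gives
$\int|g-\tilde y|\le N\lambda_0+\sum_{i<K}\rho\lambda_i\df(F_i)$.
\end{proof}

\subsection{Tight Paths}\label{sec:tight}

Let $M$ be $(\eta,q)$-optimal. An $M$-alternating path $P$ is \emph{$j$-tight}
if $\varphi_M(P)\le2q$ and the values of $p_j$ at its two ends differ by at
least $8q/\delta$.

\begin{lemma}\label{lem:tight}
A family of edge-disjoint $j$-tight paths has at most $\Theta_j(\eta,q)/(4q)$
members.
\end{lemma}
\begin{proof}
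Let $P$ be a member, with ends $u$ and $w$. Raising $\eta_j$ by $\delta$
changes $\varphi_M(P)$ by $\pm\delta(p_j(u)-p_j(w))$, because the terms of the
interior vertices cancel. Hence $\varphi_M(P)\le2q-8q$ under one of the two
tilts $\eta^\pm=\eta\pm\delta\mathbf e_j$. Split the family accordingly into
$\mathcal P^+$ and $\mathcal P^-$. Flipping all paths of $\mathcal P^\pm$
raises the defect by at most two per path, so
\[
 \Phi(\eta^\pm,q)\le\val_{\eta^\pm,q}(M)-4q|\mathcal P^\pm| .
\]
Add the two inequalities. Since the value of $M$ is affine in the tilt,
$\val_{\eta^+,q}(M)+\val_{\eta^-,q}(M)=2\Phi(\eta,q)$, and the claim follows.
\end{proof}

\subsection{The Cost of One Layer}\label{sec:one}

Write $\Delta^{(i)}=\Delta(\eta_i,q_i)$ and
$\Theta^{(i)}=\Theta_0(\eta_i,q_i)$.

\begin{lemma}\label{lem:one}
For every $i$,
$D(F_i)+\rho\lambda_i\df(F_i)\le9B+256\rho^2(\Delta^{(i)}+\Theta^{(i)})$.
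\end{lemma}
\begin{proof}
We drop the index $i$. Let $M$ be $(\eta,q)$-optimal for the whole input. We
modify $M$ near each checkpoint to obtain a competitor $A$ for
Lemma~\ref{lem:best}.

The sets $U_j=\{v:|a_v-s_j|<\tau/2\}$ are pairwise disjoint. By
Eq.~\eqref{eq:short}, all edges of $M$ and $M_j$ have length at most
$4q<\tau/4$, so those that cross $s_j$ lie inside $U_j$. Consider the subgraph
of $M\sd M_j$ induced by $U_j$, and \emph{select} each component that contains
an edge crossing $s_j$. Let $A$ be the result of flipping in $M$ all selected
components, for all $j$. The edges of $A$ that cross $s_j$ are then exactly
$S_j$. The selected components are vertex-disjoint, so their effects on the
value add up. Let $C$ be one of them, inside $U_j$.
\begin{itemize}
\item \textbf{Case 1: no edge of $M\sd M_j$ joins $C$ to an item outside
$U_j$.} Then $C$ is a whole component of $M\sd M_j$. Flipping it in $M$ and
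flipping it in $M_j$ change the respective values by opposite amounts. The
second change is nonnegative because $M_j$ is optimal, so the first is
nonpositive.
\item \textbf{Case 2: such an edge exists.} Then $C$ is a path, and the edge
is attached to an end $w$ of $C$. Hence $|a_w-s_j|\ge\tau/2-4q\ge\tau/4$.
Since $C$ crosses $s_j$, it has a subpath whose ends differ in arrival time by
at least $\tau/4=8q/\delta$. By the optimality of $M_j$, every subpath $P$ of
$C$ satisfies $\varphi_M(P)=-\varphi_{M_j}(P)\le2q$. Thus $C$ contains a
$0$-tight path, and by Eq.~\eqref{eq:flip}, flipping $C$ raises the value by
at most $4q$.
\end{itemize}
By Lemma~\ref{lem:tight}, Case~2 occurs at most $\Theta/(4q)$ times in total,
where $\Theta=\Theta^{(i)}$. Therefore
$\val_{\eta,q}(A)\le\Phi(\eta,q)+\Theta\le\frac92B$. It follows that
$D(A)\le9B$, and Eq.~\eqref{eq:defect} gives
$\df(A)\le2(\Delta^{(i)}+\Theta)/q$. Lemma~\ref{lem:best} and
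$\rho\lambda=128\rho^2q$ complete the proof.
\end{proof}

\subsection{Summing over the Layers}\label{sec:sum}

A single $\Theta^{(i)}$ may be of order $B$. The next lemma shows that this
cannot happen often, because the tilts cycle.

\begin{lemma}\label{lem:sum}
$\sum_{i=0}^K(\Delta^{(i)}+\Theta^{(i)})\le6\rho B+3KB/\rho^2$.
\end{lemma}
\begin{proof}
Indices in the same residue class modulo $\rho$ share a tilt, and their
intervals $[q_i/2,q_i]$ are disjoint. Since $\Phi$ is nondecreasing in $q$,
each class contributes at most $\frac32B$ to $\sum_i\Delta^{(i)}$. This sum is
thus at most $\frac32\rho B$.

Let $\bar q_i=q_{\rho\lfloor i/\rho\rfloor}$ be the first penalty in the cycle
that contains $i$. Monotonicity in $q$ gives
\[
 \Theta^{(i)}\le\Theta_0(\eta_i,\bar q_i)
   +2\bigl(\Phi(\eta_i,q_i)-\Phi(\eta_i,\bar q_i)\bigr).
\]
Within a residue class, the intervals $[\bar q_i,q_i]$ are again disjoint, so
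the second terms sum to at most $3\rho B$. The first terms are nonnegative,
and they telescope over a cycle with first penalty $\bar q$:
\[
 \sum_{l=0}^{\rho-1}\Theta_0(l\delta,\bar q)
 =\bigl[\Phi(0,\bar q)-\Phi(-\delta,\bar q)\bigr]
  -\bigl[\Phi(\tfrac12,\bar q)-\Phi(\tfrac12-\delta,\bar q)\bigr]
 \le6\delta B=\frac{3B}{\rho}.
\]
There are at most $K/\rho+1$ cycles, and $3B/\rho\le\frac32\rho B$. Adding the
three bounds proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We have $q_K\ge10B$ and $\Delta^{(K)}+\Theta^{(K)}\le\frac92B$. By
Lemma~\ref{lem:one},
\[
 \df(F_K)\le\frac{9B+1152\rho^2B}{1280\rho^2B}<1,
\]
so $\df(F_K)=0$. By Lemmas~\ref{lem:layers}, \ref{lem:one}, and~\ref{lem:sum},
the plan costs at most
\[
 128\rho B+18(K+1)B+512\rho^2\Bigl(6\rho B+\frac{3KB}{\rho^2}\Bigr)
 =O\bigl((K+\rho^3)B\bigr).
\]
Here $K=O(\log N/\log\log N)$ and $\rho^3=O(\log^{3/4}N)$. The plan is
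deterministic and uses only distances between arrived items, so
Lemma~\ref{lem:red} gives the theorem.\qed

\section{Extension to Non-Bipartite Matching with Delays}\label{sec:nb}

We keep the layered plan and replace the construction of the layers.

\begin{theorem}\label{thm:nb}
The MPMD problem has a deterministic $O(\log m/\log\log m)$-competitive
algorithm in every metric space. The algorithm needs no prior information
about the metric space or $m$.
\end{theorem}

In this section, edge sets are vectors over $\mathbb F_2$, so addition is
symmetric difference.

\subsection{A Cheap Forest}

We simulate the moat-growing process of Bienkowski, Kraska, Liu, and
Schmidt~\cite{BKLS} under the distance $D'(u,v)=d(u,v)+2|a_u-a_v|$. The factor
$2$ plays the role of the slow dual growth of Ahmadian et al.~\cite{ACKPZ},
who show that slow growth keeps the dual within a constant factor of $\OPT$.
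We need a variant of this fact that bounds the union of all paths used by the
process. Its proof adapts the degree count of Goemans and
Williamson~\cite{GW}.

The arrived items are partitioned into \emph{clusters}. A new item $v$ forms
its own cluster and has radius $z_v=0$. The radius grows at unit rate whenever
the cluster of $v$ has odd size. When $z_u+z_v=D'(u,v)$ for items in different
clusters, we \emph{record} the edge $uv$ and merge the two clusters.
Simultaneous merges are performed one at a time. The recorded edges form a
forest whose trees span the clusters. Since $z_u\le a_v-a_u$ when a later item
$v$ arrives, $z_u+z_v\le D'(u,v)$ always holds for items in different
clusters.

Every odd cluster has exactly one \emph{unpaired} item, and even clusters have
none. When two odd clusters merge, their unpaired items become paired. Let
$t_l$ be the time of the $l$th such merge, and let $P_l$ be the forest path
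between the two items. After the last arrival, the number of odd clusters is
even, and they grow until none is left. Hence $\partial\sum_lP_l=\sigma$.

Let $H=\bigcup_lP_l$. Let $o(t)$ be the number of odd clusters at time $t$,
and let $b(t)$ be the number of edges of $H$ with exactly one arrived end.

\begin{lemma}\label{lem:forest}
We have $\int o(t)\,dt\le2\OPT$ and $\int b(t)\,dt\le D(H)\le4\OPT$.
\end{lemma}
\begin{proof}
The \emph{load} of an edge $uv$ is the integral over time of the number of odd
clusters containing exactly one of $u,v$. It equals $z_u+z_v$ at the moment
when $u$ and $v$ first share a cluster, or at the end if they never do. So the
load is at most $D'(u,v)$, with equality for recorded edges. Every odd cluster
is left by an edge of an optimal perfect matching $M^*$. Thus
$\int o\le D'(M^*)\le2\OPT$.

Fix a time $t$ at which no arrival or merge occurs. For a cluster $C$, let
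$\deg(C)$ count the edges of $H$ with exactly one end in $C$. We claim that an
even cluster has $\deg(C)\ne1$. Suppose that an edge of $P_l$ leaves $C$. This
edge is not yet recorded, so $t_l>t$, and the ends of $P_l$ are not yet
paired. They therefore lie outside $C$, and at least two edges of $P_l$ leave
$C$.

Form a graph whose nodes are the clusters of positive degree and whose edges
are the edges of $H$ that leave a cluster. Give each of the $b(t)$ edges that
lead to a future item its own new leaf. This graph is a forest, so its degree
sum is at most twice its number of nodes. Even clusters have degree at least
two and the new leaves have degree one, so
\[
 \sum_{C\text{ odd}}\deg(C)\le2o(t)+b(t).
\]
The integral of the left side is the total load of $H$, which is $D'(H)$.
Moreover, $\int b=\sum_{uv\in H}|a_u-a_v|=D'(H)-D(H)$. Hence
$D(H)\le2\int o\le4\OPT$, and $\int b\le D(H)$.
\end{proof}

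\subsection{The Algorithm}

Let $\rho=\lceil\sqrt{\log N}\rceil\ge4$, $K=\lceil\log_\rho(37N)\rceil$,
$\tau_i=\rho^iB/N$, and $\lambda_i=5\tau_i$. For an edge set $P$, let $P[s]$
be the set of its edges with $a(e)\le s$.

We describe the layer $F=F_i$, with $\tau=\tau_i$. For $j\in\mathbb Z$, let
$W_j=\{l:(j-1)\tau<t_l\le j\tau\}$ and $s_j=(j-5)\tau$. The algorithm keeps a
set $C_j\subseteq W_{j-1}\cup W_j$ of \emph{carried} paths, initially empty.
At time $j\tau$, it performs three steps.
\begin{enumerate}
\item Among the vectors $P_l[s_j]$ with $l\in W_{j-1}\cup W_j$, choose a basis
of their span. Extend it by vectors with $l\in W_{j-2}$ to a basis for all
three sets together.
\item Express $\sum_{l\in C_{j-1}\cup W_j}P_l[s_j]$ in this basis. Let $C_j$
be the set of indices used from $W_{j-1}\cup W_j$, and let $Z_j$ be the set of
those used from $W_{j-2}$. The paths in $Z_j$ are \emph{dropped}.
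\item Set
$Q_j=\sum_{l\in C_{j-1}\cup W_j}P_l+\sum_{l\in C_j\cup Z_j}P_l$.
\end{enumerate}
The layer is $F=\sum_jQ_j\subseteq H$.

By Step~2, $Q_j[s_j]$ is empty. So $e\in Q_j$ implies $j\tau<a(e)+5\tau$, and
$F$ has lookahead $5\tau$. The paths of $C_j$ occur in both $Q_j$ and
$Q_{j+1}$ and cancel. Hence $F$ is the sum of $\sum_lP_l$ and the dropped
paths, and
\begin{equation}\label{eq:nbdef}
 \df(F)\le2\sum_j|Z_j| .
\end{equation}

\subsection{Counting the Dropped Paths}

For a time $s$ and an interval $I$, let $\rk(s,I)$ be the rank of
$\{P_l[s]:t_l\in I\}$. It is nondecreasing in $s$ and in $I$. For $s'\le s$,
the difference $\rk(s,I)-\rk(s',I)$ is the dimension of the kernel of the map
$P\mapsto P[s']$ on the span of these vectors. This difference is therefore
also nondecreasing in $I$. Define
\[
 G(\alpha,\beta)=\int_{-\infty}^{\infty}\rk\bigl(t-\alpha,(t,t+\beta]\bigr)\,dt
 \qquad(\alpha\ge0,\ 0<\beta\le\infty).
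\]
Then $G$ is nonincreasing in $\alpha$ and nondecreasing in $\beta$, and
\begin{equation}\label{eq:submod}
 G(\alpha,\beta)-G(\alpha',\beta)\le G(\alpha,\infty)-G(\alpha',\infty)
 \qquad\text{for }\alpha\le\alpha'.
\end{equation}

\begin{lemma}\label{lem:rank}
$G(0,\infty)\le6\OPT$.
\end{lemma}
\begin{proof}
Let $t_l>t$. An item of odd degree in $P_l[t]$ is either an end of $P_l$, and
hence unpaired at time $t$, or the arrived end of an edge counted by $b(t)$.
So all vectors $\partial P_l[t]$ with $t_l>t$ are supported on one set of at
most $o(t)+b(t)$ items. The linear map $\partial$ is injective on subsets of
the forest $H$. Thus $\rk(t,(t,\infty))\le o(t)+b(t)$, and
Lemma~\ref{lem:forest} applies.
\end{proof}

\begin{lemma}\label{lem:drops}
$\sum_{i=0}^K\tau_i\df(F_i)\le36\OPT$.
\end{lemma}
\begin{proof}
Fix a layer, and let $\tau=\tau_i$ and $\tau'=\rho\tau\ge4\tau$. By Step~1,
\[
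 |Z_j|\le\rk\bigl(s_j,((j-3)\tau,j\tau]\bigr)-\rk\bigl(s_j,((j-2)\tau,j\tau]\bigr).
\]
The first rank is at most $\rk(t-\tau,(t,t+4\tau])$ for every
$t\in[(j-4)\tau,(j-3)\tau]$. The second is at least $\rk(t-4\tau,(t,t+\tau])$
for every $t\in[(j-2)\tau,(j-1)\tau]$. Integrating over these intervals and
summing over $j$ gives
\begin{align*}
 \tau\sum_j|Z_j|&\le G(\tau,4\tau)-G(4\tau,\tau)\le G(\tau,\tau')-G(\tau',\tau)\\
 &=\bigl[G(\tau,\tau')-G(\tau',\tau')\bigr]
  +\bigl[G(\tau',\tau')-G(\tau,\tau)\bigr]
  +\bigl[G(\tau,\tau)-G(\tau',\tau)\bigr]\\
 &\le2\bigl[G(\tau,\infty)-G(\tau',\infty)\bigr]
  +\bigl[G(\tau',\tau')-G(\tau,\tau)\bigr],
\end{align*}
where the last step uses Eq.~\eqref{eq:submod} twice. Both brackets telescope
over $i$, so the total over all layers is at most $3G(0,\infty)$. Now apply
Lemma~\ref{lem:rank} and Eq.~\eqref{eq:nbdef}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nb}}

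Since $\tau_K\ge37B$, Lemma~\ref{lem:drops} gives $\df(F_K)=0$. Every layer
lies in $H$, so $D(F_i)\le4B$. By Lemmas~\ref{lem:layers} and~\ref{lem:drops},
the plan costs at most
\[
 5B+8(K+1)B+180\rho B=O(B\log N/\log\log N).
\]
Lemma~\ref{lem:red} completes the proof.\qed

\section{Extension to Lines, Trees, and Normed Spaces}\label{sec:line}

We return to the MBPMD problem. The following condition is a form of the
Lipschitz light maps of Cheeger and Kleiner~\cite{CK}.

\begin{definition}\label{def:light}
Let $\kappa\ge1$. A metric space is \emph{$(k,\kappa)$-light} if it has
$1$-Lipschitz functions $\phi_1,\dots,\phi_k$ with the following property. If
consecutive points of a sequence $x_0,\dots,x_l$ are within distance $h$, and
$|\phi_j(x_i)-\phi_j(x_0)|\le h$ for all $i$ and $j$, then
$d(x_0,x_l)\le\kappa h$.
\end{definition}

A $k$-dimensional normed space is $(k,k)$-light, by the coordinate functionals
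of an Auerbach basis. A weighted tree, and in particular the line, is
$(1,5)$-light. To see this, root it at the location of the first item, and let
$\phi_1$ be the depth. The tree paths between consecutive points cover the
path from $x_0$ to $x_l$. The highest point of that path is thus within $h$ of
some $x_i$ and has depth at least $\phi_1(x_0)-2h$. Hence
$d(x_0,x_l)\le2h+3h$. Evaluating $\phi_1$ requires no prior knowledge of the
tree.

\begin{theorem}\label{thm:line}
Fix $k$ and $\kappa$. In every $(k,\kappa)$-light metric space, the MBPMD
problem has a randomized $O(\sqrt{\log m})$-competitive algorithm. It needs
only the distances and the values of $\phi_1,\dots,\phi_k$ at arrived items,
and it does not know $m$.
\end{theorem}

\subsection{The Algorithm}

We use the gauges $p_0(v)=a_v$ and $p_j(v)=\phi_j(x_v)$. Let
\[
 \epsilon=\frac1{192\kappa\sqrt{\log N}},\qquad \delta=16\kappa\epsilon\le\frac1{12},
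 \qquad \omega=\frac1{4(k+1)},\qquad \tau_0=\frac BN .
\]
Draw $\eta$ once, uniformly from $[-\omega,\omega]^{k+1}$, so that
$|\eta|_1\le1/4$. At time $t$, write $\age(v)=t-a_v$. For a matching $M$ of
the arrived items, let
\[
 \Psi_t(M)=c_\eta(M)+\epsilon\sum_{v\text{ arrived, unmatched in }M}\age(v).
\]
The multiples of $\tau_0$ are the \emph{update times}. Starting from the empty
matching, at each update time $t$ the algorithm chooses a matching $M_t$ of
the arrived items that minimizes
\[
 \Psi_t(M)+\epsilon\,\|\partial M-\partial M_{t-\tau_0}\| .
\]
It keeps $y=\partial M_t$ until the next update time. By the triangle
inequality, every matching $M$ of the arrived items satisfies
\begin{equation}\label{eq:stable}
 \Psi_t(M_t)\le\Psi_t(M)+\epsilon\,\|\partial M-\partial M_t\| .
\end{equation}

\subsection{Bounding the Moving Cost by the Waiting Cost}

\begin{lemma}\label{lem:move}
The moving cost is at most the waiting cost.
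\end{lemma}
\begin{proof}
The previous matching is a candidate at time $t$, so
\[
 \epsilon\|\partial M_t-\partial M_{t-\tau_0}\|
 \le\Psi_t(M_{t-\tau_0})-\Psi_t(M_t).
\]
Moreover, $\Psi_t(M_{t-\tau_0})-\Psi_{t-\tau_0}(M_{t-\tau_0})$ is $\epsilon$
times the waiting cost during $[t-\tau_0,t]$. Sum over $t$, and use that
$\Psi$ starts at zero and is nonnegative.
\end{proof}

\subsection{The Waiting Cost at One Scale}

Fix $\eta$ and a scale $\tau=2^i\tau_0$ with $i\ge0$. Let $q=\epsilon\tau/4$,
and let $M^*$ be $(\eta,q)$-optimal for the whole input. A \emph{$\tau$-pair}
$(t,v)$ consists of an update time $t$ and an item $v$ that is unmatched in
$M_t$ and has age in $[\tau,2\tau)$.

\begin{lemma}\label{lem:walk}
For every $\tau$-pair $(t,v)$, there is a path in $M_t\sd M^*$, possibly with
no edges, that starts at $v$ and has the following properties. All of its
items $w$ satisfy $D(v,w)\le\tau/2$. It either ends at an item unmatched in
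$M^*$ or is $j$-tight for $M^*$ for some $j$.
\end{lemma}
\begin{proof}
Let $h=\tau/(4\kappa)$, so that $8q/\delta=h/2$ and $12\epsilon\tau\le h/4$.
Edges of $M^*$ have length at most $4q\le h/4$. Suppose that $e\in M_t$ has an
end of age at most $3\tau$. Eq.~\eqref{eq:stable} for $M_t\setminus\{e\}$
gives $\frac34D(e)\le c_\eta(e)\le6\epsilon\tau+\epsilon D(e)$. Hence
$D(e)\le12\epsilon\tau\le h/4$.

Follow the component of $M_t\sd M^*$ from $v$. Stop at its end, or at the
first item reached after an even number of steps at which some gauge differs
from its value at $v$ by at least $h/2$. Let $P$ be the resulting path and $w$
its last item.

We show by induction that every item of $P$ is within $\tau/2$ of $v$. If this
holds so far, the current item has age below $3\tau$, so the next edge has
length at most $h/4$. The stopping rule is checked every two steps, so all
gauges stay within $h$ of their values at $v$. By Definition~\ref{def:light},
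the next item is within $h+\kappa h\le\tau/2$ of $v$. In particular, all items
of $P$ have arrived and have age at least $\tau/2$. There are three cases.
\begin{enumerate}
\item The component ends after an even number of steps. Then $w$ is unmatched
in $M^*$.
\item The component ends after an odd number of steps. Then $w$ is unmatched
in $M_t$, and Eq.~\eqref{eq:stable} for $M_t\sd P$ gives
\[
 \varphi_{M_t}(P)\ge\epsilon\bigl(\age(v)+\age(w)-d(v,w)\bigr)\ge\epsilon\tau=4q .
\]
So $\varphi_{M^*}(P)\le-4q$, which contradicts the optimality of $M^*$.
\item The walk is stopped by a gauge $p_j$. Then $M_t\sd P$ is a matching in
which $w$ is unmatched in place of $v$. Eq.~\eqref{eq:stable} gives
$\varphi_{M_t}(P)\ge-\epsilon D(v,w)\ge-2q$. So $\varphi_{M^*}(P)\le2q$, and
$P$ is $j$-tight.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{lem:scale}
Let $Y_\tau$ be $\tau_0$ times the number of $\tau$-pairs. Then
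\[
 Y_\tau\le\frac1\epsilon\Bigl(48\Delta(\eta,q)+6\sum_{j=0}^k\Theta_j(\eta,q)\Bigr),
\]
and $Y_\tau=0$ if $\tau>6B/\epsilon$.
\end{lemma}
\begin{proof}
Split the $\tau$-pairs into $6\tau/\tau_0$ classes, by the residue of $t$
modulo $3\tau$ and by the type of $v$. Within a class, the paths of
Lemma~\ref{lem:walk} are vertex-disjoint. Indeed, the items on a path for time
$t$ arrive in $(t-\frac52\tau,t-\frac12\tau]$, and these intervals are
disjoint. For the same $t$, two unmatched items of one type lie in different
components of $M_t\sd M^*$.

A class thus contains at most $\df(M^*)\le2\Delta(\eta,q)/q$ paths that end at
an unmatched item of $M^*$, by Eq.~\eqref{eq:defect}. By
Lemma~\ref{lem:tight}, it contains at most $\Theta_j(\eta,q)/(4q)$ paths that
are $j$-tight. Multiplying by $6\tau=24q/\epsilon$ gives the first claim. If
$\tau>6B/\epsilon$, then $q>\frac32B$. In that case $\df(M^*)\le\Phi/q<1$ and
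$\Theta_j/(4q)<1$, so there are no such paths.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:line}}

Fix $j$, $q$, and all coordinates of $\eta$ except $\eta_j$. Viewing $\Phi$ as
a function of $\eta_j$, let $f(x)=\Phi(x)-\Phi(x-\delta)$. Then
$|f|\le3B\delta$ and $\Theta_j=f(\eta_j)-f(\eta_j+\delta)$, so
\begin{equation}\label{eq:mean}
 \mathbb E[\Theta_j]=\frac1{2\omega}
 \Bigl(\int_{-\omega}^{-\omega+\delta}f-\int_{\omega}^{\omega+\delta}f\Bigr)
 \le\frac{3B\delta^2}{\omega}=O(\epsilon^2B).
\end{equation}

Items of age below $2\tau_0$ contribute at most $2N\tau_0=2B$ to the waiting
cost. An older waiting item was unmatched at the last update time and had age
at least $\tau_0$ then. Hence the waiting cost is at most
$2B+\sum_\tau Y_\tau$. By Lemma~\ref{lem:scale}, only $O(\log N)$ scales
contribute, and $M_t$ is eventually perfect. The penalty $q$ doubles from one
scale to the next, so the terms $\Delta(\eta,q)$ telescope to at most
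$\frac32B$. With Eq.~\eqref{eq:mean}, the expected waiting cost is
\[
 O\bigl(B/\epsilon+\epsilon B\log N\bigr)=O\bigl(B\sqrt{\log N}\bigr).
\]
The theorem follows from Lemmas~\ref{lem:move} and~\ref{lem:red}.\qed

\section{Concluding Remarks}

Together with the lower bound of~\cite{Ashlagi}, Theorem~\ref{thm:nb}
determines the competitive ratio of the MPMD problem as a function of $m$, up
to a constant factor. In particular, neither randomization nor prior knowledge
of the metric space improves the worst case.

We have not determined the ratio of the MBPMD problem. In general metric
spaces it lies between $\Omega(\sqrt{\log m/\log\log m})$ and
$O(\log m/\log\log m)$. For randomized algorithms on the line and on trees, a
gap of $\sqrt{\log\log m}$ remains. By Theorem~\ref{thm:line}, a randomized
lower bound above $\sqrt{\log m}$ would need other metric spaces. The obstacle
to extending that theorem is that a general metric space has no bounded family
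of gauges that detects every long path.

\appendix
\section{Validity of the Reduction}\label{app:red}

We prove Lemma~\ref{lem:red} in two steps. The first removes retractions, and
the second removes the knowledge of $N$ and $B$.

\begin{lemma}\label{lem:lazy}
For every plan, there is an online algorithm whose cost on each input is at
most that of the plan.
\end{lemma}
\begin{proof}
Let $w=\sum_v\sigma_v\one_v$, summed over the arrived items that the algorithm
has not yet matched, and let $z=g-y$. List the units of $w$ and of $-z$
without cancelling any. By the triangle inequality, a cheapest pairing of this
list costs $\|w-z\|$. At each arrival and each jump of $y$, the algorithm
computes such a pairing and outputs all pairs that consist of two units of
$w$.

Outputting a pair lowers $\|w-z\|$ by at least the distance paid. An arrival
does not change $w-z$, and a jump of $y$ raises $\|w-z\|$ by at most its
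moving cost. So the total distance is at most the moving cost. After the
outputs, every remaining unit of $w$ is paired with its own unit of $-z$.
Hence $|w|\le|z|$ until the next event, and the total waiting time is at most
the waiting cost. If the plan has finite cost, then $z$ is eventually zero, so
all items are matched.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:red}]
By Lemma~\ref{lem:lazy}, it suffices to construct a plan of expected cost
$O(R(m))\OPT$. Let $\OPT_t$ be the minimum, over matchings $M$ of the items
arrived by time $t$, of $D(M)$ plus the total age of the unmatched items. This
quantity is known at time $t$. An edge $uv$ with $a_u\le t<a_v$ has length at
least $t-a_u$, so restricting a solution to the items arrived by time $t$
shows that $\OPT_t$ is nondecreasing and at most $\OPT$. It grows at rate at
most $2m$, so it is continuous. It equals $\OPT$ for large $t$.

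\emph{Start-up.} The plan pairs off arriving items at distance zero for as
long as this leaves no item waiting. If it never fails, the cost is zero.
Otherwise, let $t_0$ be the first time at which some items, say $n_0$, remain
after a maximum number of such pairs. The plan then waits until time $t_1$,
the earlier of the next arrival and $t_0+d_0/2$. Here $d_0$ is the least
positive distance between items arrived by $t_0$, or $\infty$ if there is
none. In any solution for $\OPT_{t_1}$, at least $n_0$ of the items arrived by
$t_0$ are unmatched, matched to a later item, or matched to another location.
Each accounts for a cost of at least $t_1-t_0$. So the start-up costs
$n_0(t_1-t_0)\le\OPT_{t_1}$, and $\OPT_{t_1}>0$.

\emph{Phases.} For $t\ge t_1$, let $B(t)$ be the least integer power of two
that exceeds $\OPT_t$. Let $N(t)$ be the least number of the form $2^{2^j}$
that is large enough for the hypothesis and at least twice the number of
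arrived items. Both are nondecreasing, $B(t)\le2\OPT$, and $N(t)=O(m^2)$. A
\emph{phase} is a maximal interval on which $(N(t),B(t))$ is constant. During
the phase with value $(N,B)$, we simulate the plan $\mathcal A_{N,B}$ of the
hypothesis from time $0$ and copy its current vector.

Let $t$ lie in this phase. Take the input up to time $t$. For each item left
unmatched by a minimizer for $\OPT_t$, add a partner at the same location that
arrives just after $t$. The result is a valid input with at most $N$ items and
optimum at most $B$, and $\mathcal A_{N,B}$ cannot distinguish it from the
true input up to time $t$. Hence the expected cost of $\mathcal A_{N,B}$ from
time $0$ to the end of its phase is $O(R(N)B)$.

A change of phase costs at most $\|y_{\mathrm{old}}\|+\|y_{\mathrm{new}}\|$,
and each term is at most the moving cost that the corresponding plan has
incurred so far. At time $t_1$, the first term is zero. Thus the phase $(N,B)$
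accounts for at most twice the cost of $\mathcal A_{N,B}$ up to the end of the
phase. Each value $(N,B)$ occurs at most once, and both $B$ and $R(2^{2^j})$
grow geometrically. The total is therefore within a constant factor of the
bound for the last phase, which is $O(R(m))\OPT$.
\end{proof}

\end{document}
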